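\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Embedded minimal hypersurfaces and isometric rigidity]{Embedded minimal hypersurfaces in spheres and the isometric rigidity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a closed embedded minimal hypersurface in $S^{n+1}$ is determined by its induced metric: it has no other isometric minimal immersion into a unit sphere of any dimension. We obtain similar results for mean convex hypersurfaces. In particular, we confirm the rigidity conjecture of Meeks for properly embedded surfaces of nonzero constant mean curvature in $\mathbb{R}^3$.
\end{abstract}
\maketitle

\section{Introduction}

A classical problem in surface theory asks whether a surface is determined by its metric and its mean curvature. Locally, this fails for minimal surfaces. By work of Lawson \cite{Lawson}, a simply connected minimal surface in $S^3$ which is not totally geodesic belongs to a circle of isometric minimal immersions. It also fails for closed immersed surfaces. For example, consider the parametrization
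\[F(u_1,u_2) = \frac{1}{\sqrt{2}} \, (e^{iu_1},e^{iu_2})\]
of the Clifford torus, and let $Q$ be the rotation of $\mathbb{R}^2$ which takes $(1,0)$ to $(\frac{3}{5},\frac{4}{5})$. Then $F$ and $F \circ Q$ are minimal immersions of $\mathbb{R}^2/10\pi\mathbb{Z}^2$ with the same induced metric. They are not congruent, since only the first one identifies the points $(0,0)$ and $(2\pi,0)$. On the positive side, Ramanathan \cite{Ramanathan} showed that a closed surface has only finitely many isometric minimal immersions into $S^3$, up to congruence. In $\mathbb{R}^3$, Choi, Meeks, and White \cite{CMW} proved uniqueness for properly embedded minimal surfaces with more than one end.

Embedded minimal surfaces in $S^3$ are classified in genus $0$ by Almgren's theorem \cite{Almgren}, and in genus $1$ by Brendle's solution of the Lawson conjecture \cite{Brendle}. In higher genus and in higher dimensions, the main open problem is Yau's conjecture \cite{Yau} that a closed embedded minimal hypersurface in $S^{n+1}$ has first Laplace eigenvalue $\lambda_1=n$. Kusner and Wang have conjectured, in addition, that the coordinate functions span the first eigenspace (see \cite{KM}). The general estimate of Choi and Wang \cite{Choi-Wang} gives $\lambda_1 \geq \frac{n}{2}$. The sharp statements are known under extra hypotheses, such as symmetry \cite{Choe-Soret}, \cite{KM}, constant scalar curvature \cite{Chen}, or a gap in the Dirac spectrum \cite{Zhao}.

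These conjectures predict that embeddedness restores uniqueness, because the components of any isometric minimal immersion are eigenfunctions with eigenvalue $n$. We prove this prediction for every genus, dimension, and codimension, without assumptions on the spectrum. Throughout, $\Sigma$ is a connected manifold of dimension $n \geq 2$ without boundary. Two maps $F,G$ from $\Sigma$ into unit spheres or Euclidean spaces are called congruent if $|G(x)-G(y)|=|F(x)-F(y)|$ for all $x,y \in \Sigma$. Equivalently, they differ by an ambient isometry once they are viewed as maps into a common space.

\begin{theorem}
\label{main}
Let $F: \Sigma \to S^{n+1}$ be a closed embedded minimal hypersurface with induced metric $g$. Then every isometric minimal immersion $G: (\Sigma,g) \to S^N$ is congruent to $F$. More generally, the same conclusion holds for every nonconstant harmonic map $G: (\Sigma,g) \to S^N$ which induces the metric $a^2 g$ for some function $0 \leq a \leq 1$.
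\end{theorem}

For $n=2$, the second assertion covers all conformal branched minimal immersions which do not increase lengths. The map $G$ need not be injective, and the example above shows that the injectivity of $F$ cannot be dropped.

\begin{corollary}
\label{cor}
Let $F: \Sigma \to S^{n+1}$ be a closed embedded minimal hypersurface.
\begin{itemize}
\item[(i)] Every intrinsic isometry of $\Sigma$ extends to an isometry of $S^{n+1}$.
\item[(ii)] If $f: \Sigma \to \mathbb{R}^m$ is an isometric immersion satisfying $\Delta f = -\lambda f$ with $0 < \lambda \leq n$, then $\lambda=n$ and $f$ is congruent to $F$.
\end{itemize}
\end{corollary}

Thus, Yau's conjecture holds for $\Sigma$ if and only if $\Sigma$ has some isometric immersion by first eigenfunctions. We do not prove Yau's conjecture itself. Our argument applies to families of eigenfunctions which reproduce the metric, and it gives no bound for an individual eigenfunction.

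The method is not limited to minimal hypersurfaces. We take the mean curvature $H$ to be the sum of the principal curvatures.

\begin{theorem}
\label{mean.convex}
Let $F: \Sigma \to S^{n+1}$ be a closed embedded hypersurface with $H>0$. If $G: \Sigma \to S^N$ is an isometric immersion whose mean curvature vector has length at most $H$ at each point, then $G$ is congruent to $F$.
\end{theorem}

\begin{theorem}
\label{euclidean}
Let $F: \Sigma \to \mathbb{R}^{n+1}$ be a properly embedded hypersurface with $\inf_\Sigma H>0$. If $G: \Sigma \to \mathbb{R}^N$ is an isometric immersion whose mean curvature vector has length at most $H$ at each point, then $G$ is congruent to $F$.
\end{theorem}

By Theorems \ref{main} and \ref{mean.convex}, all closed embedded hypersurfaces of constant mean curvature in spheres are rigid. For closed hypersurfaces in Euclidean space, results like Theorem \ref{euclidean} follow from the integral inequalities of Hijazi and Montiel \cite{Hijazi-Montiel} and of Miao and Wang \cite{Miao-Wang}. Related work in the spherical case relies on convexity of the boundary \cite{Hang-Wang}, \cite{Miao-Wang}, or compares surfaces which induce the same spin structure \cite{Montiel}.

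The new content of Theorem \ref{euclidean} is the noncompact case. Meeks conjectured that a complete embedded surface of constant mean curvature in $\mathbb{R}^3$, other than the helicoid, has no second isometric immersion with that mean curvature (see \cite{Meeks-Tinaglia}). For $H \neq 0$, Meeks and Tinaglia \cite{Meeks-Tinaglia} proved this when the curvature is bounded and the area or the genus grows less than quadratically; see also \cite{Smyth-Tinaglia}. Theorem \ref{euclidean} settles the case $H \neq 0$ for all properly embedded surfaces, with no bound on the curvature, the area, or the topology. The helicoid shows that the theorem fails for $H=0$.

Our proofs use the maximum principle for a function of two points. This technique is due to Huisken \cite{Huisken} and Andrews \cite{Andrews}, and it was first applied to the Lawson conjecture in \cite{Brendle}. We also borrow an idea from the uniqueness proofs for maximal surfaces in pseudo-hyperbolic spaces given by Bonsante and Schlenker \cite{BS} and by Collier, Tholozan, and Toulisse \cite{CTT}. There, one maximizes an indefinite inner product between two points, and the signature controls the mixed second derivatives.

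Let us outline the proof of Theorem \ref{main} in the isometric case. We compare the chords of $F$ and $G$ by means of the function
\begin{equation}
\label{def.Z}
Z_\rho(x,y) = \rho \, (1-\langle F(x),F(y) \rangle) - (1-\langle G(x),G(y) \rangle).
\end{equation}
Suppose that some chord of $G$ is longer than the corresponding chord of $F$. Since $F$ is embedded, we can then find $\rho>1$ such that $Z_\rho$ has a local minimum with a small positive value $z$. At that point, the minimal surface equation gives
\[\Delta_x Z_\rho = \Delta_y Z_\rho = n \, (\rho-1-z).\]
In \cite{Brendle}, the first order conditions force the two tangent planes to be mirror images of each other, and this determines the mixed derivatives. No such relation holds here. Instead, we regard $(F,G)$ as a spacelike immersion into a space whose inner product has exactly $n+2$ positive directions. The two position vectors and either one of the tangent spaces already use up all of these directions. As a result, every singular value of the mixed Hessian is at least $\rho-1$, which is too large for a minimum. Hence, no chord of $G$ is longer than the chord of $F$. As both maps have center of mass zero, all chords have the same length.

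\section{The main estimate}

In this section, $F: \Sigma \to S^{n+1}$ is an embedding with induced metric $g$, unit normal $\nu$, and mean curvature $H$. Moreover, $G: \Sigma \to S^N$ is a smooth map which induces the metric $a^2g$, where $0 \leq a \leq 1$. We write
\begin{equation}
\label{laplace}
\Delta F = -nF - H\nu, \qquad \Delta G = -na^2G - \vec{H}.
\end{equation}
The map $G$ is harmonic precisely when $\vec{H}=0$. If $a=1$, then $-\vec{H}$ is the mean curvature vector of $G$. The function $Z_\rho$ is defined by (\ref{def.Z}).

We begin with a reversed Cauchy--Schwarz inequality. By the positive index of a symmetric bilinear form, we mean the largest dimension of a positive definite subspace.

\begin{lemma}
\label{algebra}
Let $[\cdot,\cdot]$ be a symmetric bilinear form of positive index $n$ on a vector space $V$. For $j=1,2$, let $T_j$ be an $n$-dimensional Euclidean space, and let $L_j: T_j \to V$ be a linear map such that $[L_jv,L_jv] \geq \delta_j |v|^2$, where $\delta_j>0$. Then there are orthonormal bases $\{v_i\}$ of $T_1$ and $\{w_i\}$ of $T_2$ such that
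\[[L_1v_i,L_2w_i] \geq \sqrt{\delta_1\delta_2} \qquad \text{for } i=1,\dots,n.\]
\end{lemma}

\textbf{Proof.}
The subspace $P=L_1(T_1)$ is positive definite and has dimension $n$. Hence $V=P \oplus P^\perp$, and the form is nonpositive on $P^\perp$. Given a unit vector $w \in T_2$, we write $L_2w=L_1v+u$ with $u \in P^\perp$. Then
\[[L_1v,L_2w] = [L_1v,L_1v] \geq [L_2w,L_2w] \geq \delta_2.\]
In particular, $v \neq 0$. We also have $[L_1v,L_2w] = [L_1v,L_1v] \geq \delta_1|v|^2$. Multiplying these inequalities yields $[L_1v,L_2w] \geq \sqrt{\delta_1\delta_2} \, |v|$. Since $w$ is arbitrary, all singular values of the bilinear form $[L_1\cdot,L_2\cdot]$ are at least $\sqrt{\delta_1\delta_2}$. Its singular value decomposition provides the two bases. \\

In the next two propositions, we fix $\rho>1$ and a local minimum point $(\bar{x},\bar{y})$ of $Z_\rho$. We put
\[z=Z_\rho(\bar{x},\bar{y}), \qquad \delta=\rho-1, \qquad \delta_1=\rho-a(\bar{x})^2, \qquad \delta_2=\rho-a(\bar{y})^2,\]
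and we assume that $0<z<\delta$. Note that $\delta_1,\delta_2 \geq \delta$.

\begin{proposition}
\label{lower}
At $(\bar{x},\bar{y})$, the numbers $\Delta_xZ_\rho$ and $\Delta_yZ_\rho$ are nonnegative, and
\[\Delta_xZ_\rho \cdot \Delta_yZ_\rho \geq n^2\delta_1\delta_2.\]
\end{proposition}

\textbf{Proof.}
On $\mathbb{R}^{n+2} \oplus \mathbb{R}^{N+1}$, we consider the form
\[[(u,u'),(v,v')] = \rho \, \langle u,v \rangle - \langle u',v' \rangle,\]
which has positive index $n+2$. The map $X=(F,G)$ satisfies
\[[X,X]=\delta, \qquad [dX(v),dX(v)] = (\rho-a^2) \, |v|^2,\]
and
\[Z_\rho(x,y)=\delta-[X(x),X(y)].\]
The Gram matrix of $X(\bar{x})$ and $X(\bar{y})$ has diagonal entries $\delta$ and off-diagonal entries $\delta-z$. Since $0<z<\delta$, these vectors span a positive definite plane. The orthogonal complement $V$ of this plane has positive index $n$.

The image of $dX_{\bar{x}}$ is orthogonal to $X(\bar{x})$, because $[X,X]$ is constant. It is orthogonal to $X(\bar{y})$, because $(\bar{x},\bar{y})$ is a critical point of $Z_\rho$. Thus $dX_{\bar{x}}$ takes values in $V$, and so does $dX_{\bar{y}}$. By Lemma \ref{algebra}, there are orthonormal bases $\{v_i\}$ of $T_{\bar{x}}\Sigma$ and $\{w_i\}$ of $T_{\bar{y}}\Sigma$ such that
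\[\sigma := \sum_{i=1}^n [dX(v_i),dX(w_i)] \geq n\sqrt{\delta_1\delta_2}.\]
We evaluate the Hessian of $Z_\rho$ on the vectors $(\alpha v_i,\beta w_i)$ and sum over $i$. This gives
\[\alpha^2 \, \Delta_xZ_\rho - 2\alpha\beta\sigma + \beta^2 \, \Delta_yZ_\rho \geq 0\]
for all $\alpha,\beta \in \mathbb{R}$, which implies the claim. \\

\begin{proposition}
\label{upper}
Suppose that one of the following conditions holds:
\begin{itemize}
\item[(A)] $H \equiv 0$ and $\vec{H} \equiv 0$.
\item[(B)] $a \equiv 1$, $|\vec{H}| \leq H$, $\langle \nu(\bar{x}),F(\bar{y}) \rangle \leq 0$, and $\langle \nu(\bar{y}),F(\bar{x}) \rangle \leq 0$.
\end{itemize}
Then $\Delta_xZ_\rho \leq n \, (\delta_1-z)$ and $\Delta_yZ_\rho \leq n \, (\delta_2-z)$ at $(\bar{x},\bar{y})$.
\end{proposition}

\textbf{Proof.}
By symmetry, it is enough to prove the first inequality. Let $p=\langle F(\bar{x}),F(\bar{y}) \rangle$ and $p'=\langle G(\bar{x}),G(\bar{y}) \rangle$, so that $\rho p=p'+\delta-z$. From (\ref{laplace}), we obtain
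\[\Delta_xZ_\rho = n \, (\rho p-a(\bar{x})^2p') + \rho H(\bar{x}) \, \langle \nu(\bar{x}),F(\bar{y}) \rangle - \langle \vec{H}(\bar{x}),G(\bar{y}) \rangle.\]
Since $a \leq 1$ and $p' \leq 1$, we have
\[\rho p-a(\bar{x})^2p' = \delta-z+(1-a(\bar{x})^2) \, p' \leq \delta_1-z.\]
This settles case (A).

In case (B), let $q=-\langle \nu(\bar{x}),F(\bar{y}) \rangle \geq 0$. Let $q'$ be the length of the component of $G(\bar{y})$ orthogonal to $G(\bar{x})$ and to the image of $dG_{\bar{x}}$. The last two terms in the formula for $\Delta_xZ_\rho$ add up to at most $H(\bar{x}) \, (q'-\rho q)$. It therefore suffices to show that $q' \leq \rho q$.

For an orthonormal basis $\{e_i\}$ of $T_{\bar{x}}\Sigma$, put $b_i=\langle dF(e_i),F(\bar{y}) \rangle$. The first order condition at $\bar{x}$ reads $\langle dG(e_i),G(\bar{y}) \rangle = \rho b_i$. Consequently,
\[q^2=1-p^2-|b|^2, \qquad q'^2=1-p'^2-\rho^2|b|^2.\]
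It follows that
\begin{align*}
\rho^2q^2-q'^2
&= \rho^2(1-p^2)-(1-p'^2) \\
&= (1-p'+z)(1+p'+2\delta-z)-(1-p')(1+p') \geq 0,
\end{align*}
as required. \\

We will apply these estimates in the following form.

\begin{proposition}
\label{key}
Let $\rho_0>1$, and let $U \subset \Sigma \times \Sigma$ be an open set which does not meet the diagonal. Suppose that (A) holds, or that (B) holds for all $(\bar{x},\bar{y}) \in U$. If $Z_{\rho_0} \geq 0$ on $U$ and the set $K=\{(x,y) \in U: Z_{\rho_0}(x,y)=0\}$ is compact, then $K$ is empty.
\end{proposition}

\textbf{Proof.}
Suppose that $K$ is non-empty, and let $U_0 \subset U$ be a compact neighborhood of $K$. For $\rho>\rho_0$, we have
\[Z_\rho = Z_{\rho_0} + (\rho-\rho_0) \, (1-\langle F(x),F(y) \rangle).\]
Since $F$ is injective, $Z_\rho$ is positive on $U_0$. Moreover, $Z_\rho \leq 2(\rho-\rho_0)$ on $K$, while $Z_\rho$ has a positive lower bound on $\partial U_0$ which is independent of $\rho$. Hence, if $\rho$ is close to $\rho_0$, the minimum $z$ of $Z_\rho$ over $U_0$ is attained at an interior point and satisfies $0<z<\rho-1$. Propositions \ref{lower} and \ref{upper} now give $\delta_1\delta_2 \leq (\delta_1-z)(\delta_2-z)$. This is impossible, as $0<z<\min\{\delta_1,\delta_2\}$.

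\section{Proof of Theorem \ref{main}}

Let $F$ and $G$ be as in Theorem \ref{main}, so that condition (A) holds.

\begin{proposition}
\label{short}
We have $|G(x)-G(y)| \leq |F(x)-F(y)|$ for all $x,y \in \Sigma$.
\end{proposition}

\textbf{Proof.}
Let $U$ be the complement of the diagonal in $\Sigma \times \Sigma$, and let
\[\rho_0 = \sup_U \frac{|G(x)-G(y)|^2}{|F(x)-F(y)|^2}.\]
As $F$ is an embedding, the quotient is continuous on $U$. As $a \leq 1$, the number $|G(x)-G(y)|$ is bounded by the intrinsic distance of $x$ and $y$. Hence, the upper limit of the quotient at the diagonal is at most $1$. If $\rho_0>1$, it follows that $\rho_0$ is finite and is attained on a non-empty compact subset of $U$. This subset is the zero set in $U$ of the nonnegative function $Z_{\rho_0}$, which contradicts Proposition \ref{key}. \\

We can now finish the proof of Theorem \ref{main}. By Proposition \ref{short}, the function $Z_1(x,y) = \langle G(x),G(y) \rangle - \langle F(x),F(y) \rangle$ is nonnegative. Integrating the equation $\Delta G=-na^2G$ gives $\int_\Sigma a^2G=0$. Therefore,
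\[\int_{\Sigma \times \Sigma} Z_1(x,y) \, a(x)^2 \, a(y)^2 = -\Big | \int_\Sigma a^2F \Big |^2 \leq 0.\]
Thus $Z_1(x,y)=0$ whenever $a(x)$ and $a(y)$ are positive. In particular, $F$ and $G$ induce the same metric on the open set $\{a>0\}$. This means that the continuous function $a$ takes only the values $0$ and $1$. Since $\Sigma$ is connected and $G$ is nonconstant, we have $a \equiv 1$. Hence $Z_1$ vanishes identically, and $G$ is congruent to $F$. \\

\textbf{Proof of Corollary \ref{cor}.}
For (i), we apply Theorem \ref{main} to the composition of $F$ with the given isometry. For (ii), we argue as in \cite{Takahashi}. The vector $\Delta f=-\lambda f$ is normal to the immersion, so $|f|^2$ is constant. The identity $\Delta|f|^2=2n-2\lambda|f|^2$ then gives $|f|^2=\frac{n}{\lambda}$. The map $G=\sqrt{\lambda/n} \, f$ is therefore a harmonic map into $S^{m-1}$ with $a^2=\frac{\lambda}{n} \leq 1$. By Theorem \ref{main}, it is congruent to $F$. In particular, $\lambda=n$.

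\section{Proof of Theorem \ref{mean.convex}}
\label{section.mean.convex}

We identify $\Sigma$ with its image under $F$. Let $\Omega$ be the closed region bounded by $\Sigma$ for which $\nu$ is the outward normal, the sign of $H$ being fixed by (\ref{laplace}). We denote by $d(x,y)$ the length of a shortest path from $x$ to $y$ in $\Omega$. This function is continuous, and it is locally comparable to the ambient distance.

We need a simple observation, which also holds in Euclidean space. Suppose that a shortest path from $x \in \Sigma$ to $y$ is an ambient geodesic which is tangent to $\Sigma$ at $x$. Let $x(u)$ be a unit speed curve in $\Sigma$ with the same initial point and initial velocity. At time $u$, the two curves are at distance $O(u^2)$. Hence,
\begin{equation}
\label{tangent}
d(x(u),y) \leq d(x,y)-u+O(u^2) \qquad \text{as } u \searrow 0.
\end{equation}

\begin{proposition}
\label{visible}
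Under the assumptions of Theorem \ref{mean.convex}, the spherical distance $d'(x,y)$ between $G(x)$ and $G(y)$ is at most $d(x,y)$.
\end{proposition}

\textbf{Proof.}
Suppose that this is false. Then
\[\rho_0 = \sup_{x \neq y} \frac{1-\cos d'(x,y)}{1-\cos \min\{d(x,y),\pi\}} > 1.\]
As in Proposition \ref{short}, the supremum is attained on a non-empty compact set $K$ which is disjoint from the diagonal. Let $t_0 \in (0,\pi)$ be defined by $\sqrt{\rho_0} \, \sin \frac{t_0}{2}=1$, and put
\[\omega(t)=2 \arcsin \Big ( \sqrt{\rho_0} \, \sin \frac{t}{2} \Big ) \qquad \text{for } 0 \leq t \leq t_0.\]
Then $d' \leq \omega(d)$ whenever $d \leq t_0$. On $K$, we have $d \leq t_0$ and $d'=\omega(d)$. The formula
\[\omega'(t)^2 = 1+\frac{\rho_0-1}{1-\rho_0\sin^2 \frac{t}{2}}\]
shows that $\omega$ is strictly convex and $\omega' \geq \sqrt{\rho_0}$.

Let $(x,y) \in K$, and consider a shortest path from $x$ to $y$ in $\Omega$. If this path met $\Sigma$ at an intermediate point $w$, we would have
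\[d'(x,y) \leq \omega(d(x,w))+\omega(d(w,y)) < \omega(d(x,y)).\]
The path therefore lies in the interior of $\Omega$ except for its endpoints, so it is an arc of a great circle of length less than $\pi$. If it were tangent to $\Sigma$ at $x$, then (\ref{tangent}) would give
\[d'(x,y)-u \leq d'(x(u),y) \leq \omega(d(x,y))-\sqrt{\rho_0} \, u+O(u^2),\]
which is absurd. Thus, the arc is transversal to $\Sigma$ at $x$, and likewise at $y$.

These properties persist under small displacements of the endpoints. Hence, $K$ has an open neighborhood $U$, disjoint from the diagonal, on which $d$ equals the spherical distance and $\langle \nu(x),F(y) \rangle$ and $\langle \nu(y),F(x) \rangle$ are negative. Condition (B) holds on $U$, and $Z_{\rho_0}$ is nonnegative on $U$ with zero set $K$. This contradicts Proposition \ref{key}. \\

Theorem \ref{mean.convex} follows from Proposition \ref{visible} and the next result. We state the latter for Euclidean space as well.

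\begin{proposition}
\label{rigid}
Let $F$ and $G$ satisfy the assumptions of Theorem \ref{mean.convex} or Theorem \ref{euclidean}. Suppose that $|G(x)-G(y)| \leq |F(x)-F(y)|$ whenever $x,y \in \Sigma$ are joined by a minimizing ambient geodesic contained in $\Omega$. Then $G$ is congruent to $F$.
\end{proposition}

\textbf{Proof.}
Let $\kappa \in \{0,1\}$ be the ambient curvature. We define the second fundamental forms $h$ and $B$ by
\[\nabla^2F=-\kappa \, g \, F-h \, \nu, \qquad \nabla^2G=-\kappa \, g \, G-B.\]
Thus $\operatorname{tr} h=H$, $\operatorname{tr} B=\vec{H}$, and $d\nu(v)=dF(hv)$.

Let $v$ be a unit tangent vector with $h(v,v)>0$, and let $\gamma$ be the geodesic in $\Sigma$ with $\gamma'(0)=v$. Consider the signed distance from $\Sigma$, taken positive in $\Omega$. For small $t$, it is concave along the ambient segment from $\gamma(-t)$ to $\gamma(t)$, so this segment lies in $\Omega$. The curves $c_F=F \circ \gamma$ and $c_G=G \circ \gamma$ therefore satisfy
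\begin{equation}
\label{chords}
|c_G(t)-c_G(-t)| \leq |c_F(t)-c_F(-t)|.
\end{equation}
For any unit speed curve $c$ in Euclidean space, Taylor expansion gives
\begin{align}
\label{taylor}
|c(t)-c(-t)|^2 &= 4t^2-\frac{4}{3} \, |c''|^2 \, t^4 \notag \\
&+ \Big ( \frac{8}{45} \, |c'''|^2-\frac{2}{15} \, (|c''|^2)'' \Big ) \, t^6+O(t^8),
\end{align}
where the derivatives are taken at $0$. Comparing the terms of order four, we obtain
\begin{equation}
\label{order.four}
|B(v,v)| \geq h(v,v).
\end{equation}

We claim that $B=h \, \xi$ for a unit normal vector $\xi$. Fix a point, and choose an orthonormal basis in which $h$ is diagonal, with eigenvalues $\lambda_i$. Since $F$ and $G$ induce the same metric, the Gauss equations give
\begin{equation}
\label{gauss}
\langle B_{ii},B_{jj} \rangle = \lambda_i\lambda_j+|B_{ij}|^2 \qquad \text{for } i \neq j.
\end{equation}
Let $I=\{i: \lambda_i>0\}$. By (\ref{order.four}) and (\ref{gauss}), we have
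\begin{equation}
\label{products}
\langle B_{ii},B_{jj} \rangle \geq \lambda_i\lambda_j \qquad \text{for all } i \in I \text{ and all } j.
\end{equation}
Put $b=\sum_{i \in I} B_{ii}$ and $\ell=\sum_{i \in I} \lambda_i$. Then $|b| \geq \ell \geq H>0$ by (\ref{products}). Using (\ref{products}) once more, we find
\[|b| \, H \geq \langle b,\vec{H} \rangle \geq |b|^2-\ell \, (\ell-H) \geq |b|^2-|b| \, (|b|-H) = |b| \, H.\]
Equality holds at each step. Hence $|b|=\ell$, the vector $\xi=b/|b|$ satisfies $\vec{H}=H\xi$, and equality holds in (\ref{products}). Summing (\ref{products}) over $i \in I$ gives $\langle \xi,B_{jj} \rangle=\lambda_j$ for every $j$. On the other hand, the sum of the equations (\ref{gauss}) is $|\vec{H}|^2-|B|^2=H^2-|h|^2$, so $|B|^2=\sum_j \lambda_j^2$. The $\xi$-components of the diagonal entries thus account for the whole norm of $B$. This proves the claim.

The field $\xi=\vec{H}/H$ is smooth, and $d\xi(v)=dG(hv)+\nabla_v^\perp \xi$. We return to the geodesic $\gamma$ and put $k=h(\gamma',\gamma')$. Then
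\[c_F''=-\kappa \, c_F-k \, \nu, \qquad c_G''=-\kappa \, c_G-k \, \xi.\]
Consequently, along $\gamma$,
\[|c_G''|^2=|c_F''|^2, \qquad |c_G'''|^2=|c_F'''|^2+k^2 \, |\nabla_{\gamma'}^\perp \xi|^2.\]
The terms of order six in (\ref{chords}) and (\ref{taylor}) now imply that $\nabla_v^\perp \xi=0$. The vectors $v$ with $h(v,v)>0$ span each tangent space, so $\nabla^\perp \xi=0$.

Finally, let $O(x)$ be the linear isometric map which takes $dF_x(v)$ to $dG_x(v)$, $\nu(x)$ to $\xi(x)$, and, if $\kappa=1$, $F(x)$ to $G(x)$. The two frames satisfy the same Gauss and Weingarten equations, so $O(x)$ is independent of $x$. Thus $G-OF$ is constant, and the maps are congruent.

\section{Proof of Theorem \ref{euclidean}}

We again identify $\Sigma$ with its image, and we define $\Omega$ and $d$ as in Section \ref{section.mean.convex}. We now have $\Delta F=-H\nu$ and $\Delta G=-\vec{H}$. Let $H_0=\inf_\Sigma H$ and $s(x,y)=|G(x)-G(y)|$. By Proposition \ref{rigid}, it suffices to show that $s \leq d$.

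Suppose, on the contrary, that $\tau s(x_0,y_0)>d(x_0,y_0)$ for some points $x_0,y_0 \in \Sigma$ and some $\tau \in (0,1)$. Since $\Sigma$ may be noncompact, we have to localize. Let $\varepsilon=\frac{1}{60}(1-\tau^2)$. For large $R$, we define a $C^2$ function on $\mathbb{R}^{n+1}$ by
\[\varphi(x)=\varepsilon R \, \Big ( 1-\frac{|x|^2}{R^2} \Big )_+^3.\]
Its Euclidean derivatives satisfy
\begin{equation}
\label{cutoff}
|D\varphi| \leq 6\varepsilon, \qquad |D\varphi|^2 \leq \frac{36\varepsilon}{R} \, \varphi, \qquad |D^2\varphi| \leq \frac{C}{R}.
\end{equation}
Here and below, $C$ depends only on $n$ and $\tau$. Put $W(x,y)=\varphi(x)+\varphi(y)$ and
\begin{equation}
\label{Lambda}
\Lambda=\sup_{x \neq y} \frac{s \, (W-d)}{d}.
\end{equation}
Evaluating at $(x_0,y_0)$ shows that $\Lambda>2\varepsilon R/\tau$ if $R$ is large. In particular, $W \leq \tau\Lambda$ and $\Lambda^{-1} \leq C/R$. The quotient in (\ref{Lambda}) is positive only on a bounded set, and its upper limit at the diagonal is at most $2\varepsilon R$. Since $\Sigma$ is properly embedded, the supremum is attained at a pair $\bar{x} \neq \bar{y}$. At this pair, $s>0$ and $d<W$.

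\begin{lemma}
\label{segment}
The segment from $\bar{x}$ to $\bar{y}$ lies in the interior of $\Omega$ except for its endpoints, and it is transversal to $\Sigma$ at both of them.
\end{lemma}

\textbf{Proof.}
We write $s,d,W$ for the values at $(\bar{x},\bar{y})$, so that $s=\Lambda d/(W-d)$. Suppose that a shortest path in $\Omega$ from $\bar{x}$ to $\bar{y}$ meets $\Sigma$ at an intermediate point $w$. Put $d_1=d(\bar{x},w)$ and $d_2=d(w,\bar{y})$. Since $6\varepsilon<1$, we have
\[W(\bar{x},w)-d_1 \geq W-6\varepsilon d_2-d_1>W-d.\]
Similarly, $W(w,\bar{y})-d_2>W-d$. By (\ref{Lambda}), this implies
\[s \leq s(\bar{x},w)+s(w,\bar{y}) < \frac{\Lambda \, (d_1+d_2)}{W-d}=s,\]
a contradiction. Hence, the path is a straight segment which meets $\Sigma$ only at its endpoints.

Suppose next that it is tangent to $\Sigma$ at $\bar{x}$, and let $x(u)$ be as in (\ref{tangent}). For small $u>0$, we have $W(x(u),\bar{y})-d(x(u),\bar{y}) \geq W-d$. It follows that
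\[s-u \leq s(x(u),\bar{y}) \leq s-\frac{\Lambda}{W-d} \, u+O(u^2).\]
This is impossible, because $\Lambda>W$. The same argument applies at $\bar{y}$. \\

By Lemma \ref{segment}, the function $d$ agrees with $r=|x-y|$ near $(\bar{x},\bar{y})$. Let $\theta(s)=s/(\Lambda+s)$. In view of (\ref{Lambda}), the function
\[Z=r-W \, \theta(s)\]
is nonnegative near $(\bar{x},\bar{y})$ and vanishes at that point. From now on, all quantities are evaluated there. Put
\[e=\frac{\bar{x}-\bar{y}}{r}, \qquad e'=\frac{G(\bar{x})-G(\bar{y})}{s}, \qquad t=W \, \theta'(s).\]
We have $\langle \nu(\bar{x}),e \rangle>0>\langle \nu(\bar{y}),e \rangle$. Since $r=W\theta$ and $\theta'=\Lambda/(\Lambda+s)^2$, we also have
\begin{equation}
\label{theta}
0<t \leq \tau, \qquad ts \leq r, \qquad \theta' \leq \frac{1}{\Lambda}, \qquad W \, |\theta''| \leq \frac{2}{\Lambda}.
\end{equation}

At either of the two points, the first order condition takes the form
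\[\langle v,e \rangle = t \, \langle dG(v),e' \rangle \pm \theta \, \langle D\varphi,v \rangle\]
for all tangent vectors $v$. Let $m=\max\{|D\varphi(\bar{x})|,|D\varphi(\bar{y})|\}$ and $E=2t\theta m+\theta^2m^2$. Then
\begin{equation}
\label{first.order}
\big | \langle v,e \rangle^2-t^2 \, \langle dG(v),e' \rangle^2 \big | \leq E \, |v|^2.
\end{equation}
By (\ref{cutoff}) and (\ref{theta}), the error term satisfies
\begin{equation}
\label{error}
E \leq 18\varepsilon, \qquad \frac{E}{r} = 2\theta'm+\frac{\theta m^2}{W} \leq \frac{C}{R}.
\end{equation}

We equip $e^\perp \oplus e'^\perp$ with the form $[(u,u'),(v,v')]=\langle u,v \rangle-t^2\langle u',v' \rangle$, which has positive index $n$. For a tangent vector $v$ at $\bar{x}$ or $\bar{y}$, let $Lv$ be the pair formed by the projections of $v$ to $e^\perp$ and of $dG(v)$ to $e'^\perp$. By (\ref{first.order}),
\[(1-t^2-E) \, |v|^2 \leq [Lv,Lv] \leq (1-t^2+E) \, |v|^2,\]
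and the factor on the left is positive. Lemma \ref{algebra} gives orthonormal bases $\{v_i\}$ of $T_{\bar{x}}\Sigma$ and $\{w_i\}$ of $T_{\bar{y}}\Sigma$ such that $[Lv_i,Lw_i] \geq 1-t^2-E$. Therefore,
\begin{equation}
\label{coupling}
\sum_{i=1}^n [Lv_i-Lw_i,Lv_i-Lw_i] \leq 4nE.
\end{equation}

Let $\mathcal{L}$ denote the sum of the second derivatives along the geodesics in $\Sigma \times \Sigma$ with initial velocities $(v_i,w_i)$. Writing $Lv_i-Lw_i=(u_i,u_i')$, we compute
\begin{align*}
\mathcal{L}r &= \frac{1}{r} \sum_{i=1}^n |u_i|^2-H(\bar{x}) \, |\langle \nu(\bar{x}),e \rangle|-H(\bar{y}) \, |\langle \nu(\bar{y}),e \rangle|, \\
\mathcal{L}s &= \frac{1}{s} \sum_{i=1}^n |u_i'|^2-\langle \vec{H}(\bar{x}),e' \rangle+\langle \vec{H}(\bar{y}),e' \rangle.
\end{align*}
The first derivatives of $s$ and $W$ along these geodesics are bounded by $2$. Moreover, $|\Delta_\Sigma \varphi| \leq 6\varepsilon H+C/R$. Using (\ref{theta}) and $\theta \leq 1$, we obtain
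\[|\mathcal{L}(W\theta(s))-t \, \mathcal{L}s| \leq 6\varepsilon \, (H(\bar{x})+H(\bar{y}))+\frac{C}{R}.\]
Since $t/s \geq t^2/r$, the inequalities (\ref{error}) and (\ref{coupling}) give
\[\frac{1}{r} \sum_{i=1}^n |u_i|^2-\frac{t}{s} \sum_{i=1}^n |u_i'|^2 \leq \frac{4nE}{r} \leq \frac{C}{R}.\]
For $x \in \{\bar{x},\bar{y}\}$, let $q(x)=|\langle \nu(x),e \rangle|$, and let $q'(x)$ be the length of the component of $e'$ orthogonal to the image of $dG_x$. Then $|\langle \vec{H}(x),e' \rangle| \leq H(x) \, q'(x)$. Combining the preceding estimates, we arrive at
\begin{equation}
\label{final}
0 \leq \mathcal{L}Z \leq \frac{C}{R}-\sum_{x \in \{\bar{x},\bar{y}\}} H(x) \, \big ( q(x)-t \, q'(x)-6\varepsilon \big ).
\end{equation}

It remains to estimate the last factor. We apply (\ref{first.order}) to a unit vector in the direction of the tangential part of $e$, if that part is nonzero. In either case, we obtain $1-q^2 \leq t^2(1-q'^2)+E$. Hence,
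\[q^2-t^2q'^2 \geq 1-\tau^2-18\varepsilon=42\varepsilon.\]
Since $q+tq' \leq 2$, this implies $q-tq' \geq 21\varepsilon$. Substituting into (\ref{final}) yields $30\varepsilon H_0 \leq C/R$, which is false for large $R$. Thus $s \leq d$, and Theorem \ref{euclidean} follows from Proposition \ref{rigid}.

\end{document}
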